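\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator*{\av}{av}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\br}[1]{\langle #1\rangle}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
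\newtheorem{remark}[theorem]{Remark}

\title{Universal large deviations for the gap statistics of the full Wigner spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the exponential rate at which a single real Wigner matrix violates Wigner-Dyson-Mehta statistics. For any sub-Gaussian entry distribution, including random signs, the empirical distribution of all $N-1$ eigenvalue gaps satisfies a large deviation principle with speed $N$ and the rate function of the GOE. In particular, quenched universality fails only with exponentially small probability. The proof rests on a result about eigenvectors: outside an event of probability $e^{-cN^2}$, \emph{every} bounded matrix that commutes with a Wigner matrix and is orthogonal to its smooth functions has asymptotically Gaussian entries.
\end{abstract}
\maketitle

\section{Introduction}

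Wigner's hypothesis is a statement about one Hamiltonian: the histogram of its level spacings should follow a universal law. The classical proofs of Wigner-Dyson-Mehta (WDM) universality, e.g.~\cite{ESY,TV,EYgap}, average over a matrix ensemble instead. The \emph{quenched} form, where the gaps are sampled from one fixed Wigner matrix, was proven by Cipolloni, Erd\H{o}s and Schr\"oder~\cite{CES} outside an exceptional set of probability $N^{-\kappa}$ (see also~\cite{SV} for invariant ensembles and~\cite{Zhang} for rates for a single gap). This leaves open how rare the exceptions are. How many of the $2^{N(N+1)/2}$ symmetric sign matrices have the wrong histogram, and which histograms occur?

For Gaussian matrices the answer is known. Lebl\'e and Serfaty~\cite{LS} used the explicit joint density of the eigenvalues to prove a large deviation principle (LDP) with speed $N$ for their local statistics. Erbar, Huesmann and Lebl\'e~\cite{EHL} showed that the rate function vanishes only at the sine process. For sign matrices we are not aware of any exponential bound. Nor is it evident that the answer should be universal: the large deviations of the top eigenvalue have the same speed, and they do depend on the entry distribution~\cite{CDG}.

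In this paper we prove that the LDP of~\cite{LS} holds, with the same rate function, for all real Wigner matrices with sub-Gaussian entries. Thus WDM universality extends to exponentially unlikely events. For example, the proportion of sign matrices whose gaps follow the law of the \emph{wrong} symmetry class is $e^{-cN}$ to leading exponential order, with the same $c\in(0,\infty)$ as for the GOE.

We have to compute $\log\E e^{F}$ for extensive observables $F$, such as the sum of a test function over all gaps. Resampling one entry moves each eigenvalue by a fraction $N^{-1/2}$ of a gap, and these $N$ small effects add up to a change of $F$ of order one. Hence all orders in the Taylor expansion of $e^F$ have the same size, and Green function comparison by moment matching breaks down. We replace it by two mechanisms.

The first is a \emph{resummation}. If an entry changes by $h/\sqrt N$, then $F$ changes by $hF'+h^2F''/2+o(1)$. Here $F''$ turns out to be nearly the same for all entries, while $F'$ is proportional to the corresponding entry of a matrix $M$ that commutes with $H$. If the entries of $M$ are Gaussian, then the symmetry between the old and the new entry forces the average of $F''+(F')^2$ to vanish. This says precisely that $\log \E e^F$ does not notice a small Gaussian component. The use of exchangeable pairs at the exponential level goes back to Chatterjee~\cite{Cha}.

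The second mechanism is the \emph{Gaussianity of the commutant}. Gaussian fluctuations of typical eigenvectors are well understood~\cite{BY}, but our $M$ depends on $H$ in an uncontrolled way, and $H$ is drawn from an exponentially tilted law. We therefore prove Gaussianity for all relevant $M$ simultaneously, with failure probability $e^{-cN^2}$. This resembles the theorem of Backhausz and Szegedy on almost eigenvectors of regular graphs~\cite{BS}, with the adjacency operator replaced by $Y\mapsto[H,Y]$, although the proof is different. We show that resampling a sparse random set of entries rotates the eigenvectors in the same way as Gaussian noise.

Once a Gaussian component is present, we couple two Dyson Brownian motions (DBM) as in~\cite{BEYY}. The monotonicity of the gap dynamics, found by Tsai~\cite{Tsai} (see also~\cite{AH}), yields a weighted $\ell^1$ contraction. Discrepancies of opposite sign annihilate, much as in Liggett's coupling of exclusion processes~\cite{Lig}. This estimate is pathwise, so it survives exponential tilting.

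\subsection*{Notations and conventions}
For $N\times N$ matrices we write $\br{A}:=N^{-1}\Tr A$ and $\|A\|_2:=\br{A^*A}^{1/2}$, while $\|A\|$ is the operator norm. The symbol $\av_a$ denotes the average over an index $a$. The semicircle law is $\mu$, with density $\rho$ and Stieltjes transform $m_{\rm sc}$. Spaces of probability measures carry the weak topology, and distances between probability measures are in the bounded Lipschitz metric unless stated otherwise. We write $f\lesssim g$ for $f\le Cg$ with $C$ independent of $N$, and $\Ent(\nu|\Prob)$ for the relative entropy.

\section{Main results}

We consider real symmetric Wigner matrices with a deformation of bounded rank.

\begin{assumption}\label{ass}
Let $H=W+B$, where $W=N^{-1/2}(X_{ab})$ is real symmetric with independent entries up to symmetry. The $X_{ab}$ with $a<b$ have a common law $\varpi$ of mean zero and variance one, and $\E\exp(X_{ab}^2/C_0)\le2$ for all $a\le b$. The matrix $B$ is deterministic and real symmetric, with rank at most $C_0$ and $\|B\|_2\le C_0$. The entry distributions and $B$ may depend on $N$, but $C_0$ may not.
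\end{assumption}

This covers sign matrices and the normalised adjacency matrix of the random graph $G(N,p)$ for fixed $p\in(0,1)$. Given the eigenvalues $\lambda_1\le\dots\le\lambda_N$ of $H$, the \emph{empirical gap distribution} is
\[
\fe(H):=\frac1{N-1}\sum_{i=1}^{N-1}\delta_{N\rho(\lambda_i)(\lambda_{i+1}-\lambda_i)}.
\]
Let $p_1$ and $p_2$ be the Gaudin-Mehta laws, i.e.\ the gap distributions of the $\mathrm{Sine}_1$ and $\mathrm{Sine}_2$ processes. We first state what our main theorem says about gaps.

\begin{corollary}[to Theorem~\ref{thm:ldp}]\label{cor}
Under Assumption~\ref{ass}, $\fe(H)$ satisfies an LDP with speed $N$ and the same good rate function $\cJ$ as for the GOE. This function vanishes only at $p_1$, and $\cJ(p_2)<\infty$. In particular, for every $\epsilon>0$ there is $c=c(\epsilon)>0$ such that
\begin{equation}\label{eq:exp}
\Prob\Bigl(\sup_{y\ge0}\bigl|\fe(H)([0,y])-p_1([0,y])\bigr|>\epsilon\Bigr)\le e^{-cN},\qquad N\ge N_0(\epsilon,C_0).
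\end{equation}
For small $\epsilon$ and large $N$ the left-hand side is at least $e^{-CN}$.
\end{corollary}

\subsection{Large deviations of the empirical field}
Let $\mathrm{Conf}$ be the space of locally finite point configurations on $\R$, with multiple points allowed, equipped with the vague topology. All local spectral statistics of $H$ are encoded in its \emph{empirical field}
\[
\fP(H):=\frac14\int_{-2}^2\delta_{(E,\xi_E)}\,\dif E,\qquad \xi_E:=\sum_{j=1}^N\delta_{N(\lambda_j-E)},
\]
which is a probability measure on $[-2,2]\times\mathrm{Conf}$.

We use two published results. By~\cite[Theorem~1]{LS}, the empirical field of the GOE satisfies an LDP with speed $N$ and good rate function
\[
\cI=\mathcal F_1-\min\mathcal F_1,\qquad \mathcal F_\beta=\tfrac\beta2\overline{\mathbb W}+\overline{\mathrm{ent}}.
\]
Here $\overline{\mathbb W}$ is the renormalised logarithmic energy and $\overline{\mathrm{ent}}$ is the specific entropy relative to the Poisson process. If $\cI(P)<\infty$, then under $P$ the energy $E$ is uniform and, given $E$, the configuration is stationary with intensity $\rho(E)$. By~\cite{EHL} and scaling, $\mathcal F_\beta$ has a unique minimiser, for which this configuration is the $\mathrm{Sine}_\beta$ process.

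\begin{theorem}[Universality of large deviations]\label{thm:ldp}
Under Assumption~\ref{ass}, $\fP(H)$ satisfies an LDP with speed $N$ and rate function $\cI$. Equivalently, for every bounded continuous $\Psi$,
\[
\lim_{N\to\infty}\frac1N\log\E e^{N\Psi(\fP(H))}=\sup_P\,\bigl[\Psi(P)-\cI(P)\bigr].
\]
\end{theorem}

\begin{remark}
(i) By~\eqref{eq:exp} and~\eqref{eq:ent} below, quenched universality holds for every ensemble whose entropy relative to a Wigner ensemble is $o(N)$, however dependent its entries are. An example is the uniform measure on any set of sign matrices of density $e^{-o(N)}$.

(ii) Let $W_1,\dots,W_n$ be independent centred Wigner matrices as in Assumption~\ref{ass}. All matrices $\sum_\alpha x_\alpha W_\alpha$ with $|x|=1$ satisfy that assumption uniformly. Apply~\eqref{eq:exp} on an $N^{-4}$-net of the sphere. If $n\le c'N/\log N$, it follows that, outside an exponentially unlikely event, $\fe(\sum_\alpha x_\alpha W_\alpha)$ is $2\epsilon$-close to $p_1$ for \emph{every} $x$. For $n=2$ this is the monoparametric ensemble of Gharibyan, Pattison, Shenker and Wells studied in~\cite{CES}, now without exceptional parameter values.

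(iii) We do not treat complex entries or deformations of large rank, and $\epsilon$ in~\eqref{eq:exp} is fixed. The results of~\cite{CES} on a single index or a short window are therefore not contained in ours.
\end{remark}

\subsection{Gaussianity of the commutant}
Our second main result concerns eigenvectors.

\begin{theorem}\label{thm:comm}
Let $W$ be as in Assumption~\ref{ass}. For every $\epsilon>0$ there are $\delta,c>0$ such that for large $N$ the following holds with probability at least $1-e^{-cN^2}$. For every real symmetric $Y$ with
\begin{equation}\label{eq:comm}
\|Y\|\le1,\qquad \|[W,Y]\|_2\le\delta,\qquad \sup_g|\br{Yg(W)}|\le\delta,
\end{equation}
where $g$ runs over the $1$-Lipschitz functions bounded by one, the empirical measure $\av_{a,b}\delta_{(X_{ab},\sqrt NY_{ab})}$ is within distance $\epsilon$ of $\varpi\otimes\mathcal N(0,\br{Y^2})$.
\end{theorem}

The last condition in~\eqref{eq:comm} is needed, as the example $Y=W/3$ shows.

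\section{Universality of large deviations: Proof of Theorem~\ref{thm:ldp} and Corollary~\ref{cor}}

Let $U$ be an independent GOE matrix with off-diagonal variance $1/N$, and set $H_s:=H+\sqrt sU$. We only use times $s\le K/N$ with $K$ fixed. We write $G(z)$ for the resolvent of the matrix under consideration and $m(z):=\br{G(z)}$.

A sequence of probability measures $\nu$ on the underlying space is called \emph{$A$-admissible} if $\Ent(\nu|\Prob)\le AN$. Recall the entropy inequalities
\begin{equation}\label{eq:ent}
\E_\nu Z\le\Ent(\nu|\Prob)+\log\E e^Z,\qquad \nu(\Omega)\le\frac{\Ent(\nu|\Prob)+\log2}{\log(1/\Prob(\Omega))}.
\end{equation}
For admissible $\nu$, events of probability $e^{-cN^2}$ are therefore negligible, and $\E_\nu(\|W\|^2+\|U\|^2+\av_aX_{aa}^2)\lesssim1$.

We use three standard facts about Stieltjes transforms.
\begin{itemize}
\item[(S1)] If $f$ maps the upper half-plane to itself, then $|f'(z)|\le\Im f(z)/\Im z$.
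\item[(S2)] If $f$ is the Stieltjes transform of a finite signed measure $\varsigma$, then $|\{E:|f(E+\ii\eta)|>T\}|\le CT^{-1}\|\Im f(\cdot+\ii\eta)\|_{L^1}\le C'T^{-1}|\varsigma|(\R)$. This is the weak-type bound for the Hilbert transform.
\item[(S3)] Adding a matrix of rank $k$, or deleting $k$ rows and columns, changes $G(z)$ by at most $2k/\Im z$ in trace norm.
\end{itemize}
By (S3) and approximation of $g$ by resolvents, for every bounded Lipschitz $g$ and admissible $\nu$,
\begin{equation}\label{eq:macro}
\|g(H_s)-g(W)\|_2\to0\quad\text{in $\nu$-probability},
\end{equation}
uniformly over $g$ with bounded supremum norm and Lipschitz constant.

The following a priori estimate is proven in Appendix~\ref{app}. Throughout, $p:=41/40$.

\begin{proposition}\label{prop:ll}
Let $\nu$ be $A$-admissible and $\kappa>0$. For $1/2\le\ell\le N$, the resolvent of $H$ at $z=E+\ii\ell/N$ satisfies
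\begin{equation}\label{eq:ll}
\E_\nu\int_{-3}^3\av_a|G_{aa}(z)|^p\,\dif E\le C,\qquad
\E_\nu\int_{-2+\kappa}^{2-\kappa}|m(z)-m_{\rm sc}(z)|\,\dif E\le C\ell^{-1/16},
\end{equation}
with $C=C(A,C_0,\kappa)$.
\end{proposition}

Since $H_s/\sqrt{1+s}$ also satisfies Assumption~\ref{ass}, the same bounds hold for $H_s$ and $\ell\ge1$, up to an additive $o(1)$ and with constants independent of $K$.

Theorem~\ref{thm:ldp} follows from the next two propositions, which are proven in Sections~\ref{sec:dbm} and~\ref{sec:comp}. Note that all empirical fields lie in the compact set $\mathcal M$ of those $P$ for which the expected number of points in $(-R,R)$ is at most $R/2$ for every $R$.

\begin{proposition}\label{prop:dbm}
Let $H^\circ$ be a GOE matrix. For any $A,\epsilon>0$ there are $K$ and a coupling such that, for large $N$, the distance between $\fP(H_{K/N})$ and $\fP(H^\circ_{K/N})$ is at most $\epsilon$ with probability at least $1-e^{-AN}$.
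\end{proposition}

\begin{proposition}\label{prop:comp}
Let $\Psi$ be continuous on $\mathcal M$ and set $\Lambda(H):=N^{-1}\log\E e^{N\Psi(\fP(H))}$. Then $\Lambda(H_{K/N})-\Lambda(H)\to0$ for every fixed $K$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:ldp}]
The function $\Psi$ is uniformly continuous on $\mathcal M$. By Proposition~\ref{prop:dbm} with $A>2\|\Psi\|_\infty$, we can make $\limsup_N|\Lambda(H_{K/N})-\Lambda(H^\circ_{K/N})|$ arbitrarily small by the choice of $K$. Applying Proposition~\ref{prop:comp} to $H$ and to $H^\circ$ gives $\Lambda(H)-\Lambda(H^\circ)\to0$. The claim now follows from~\cite{LS}, since for good rate functions the LDP is equivalent to the Laplace principle~\cite[Section~1.2]{DE}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Fix $0\le\chi\in C_c(\R)$ with $\int\chi=1$. For $\cI(P)<\infty$ define $\Gamma(P)$ by
\[
\int f\,\dif\Gamma(P):=4\int\sum_i\chi(x_i)f\bigl(\rho(E)(x_{i+1}-x_i)\bigr)\,P(\dif E,\dif\xi),
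\]
where $x_i$ are the ordered points of $\xi$. By stationarity this is a probability measure. For $0\le f\in C_c$ the integrand becomes continuous and non-negative after multiplication by a cutoff $\theta(E)$ supported in $(-2,2)$. Its integral against $4\fP(H)$ is at most $\int f\,\dif\fe(H)+o(1)$. Hence, for any deterministic sequence with $\fP(H_N)\to P$, we have $\liminf\int f\,\dif\fe(H_N)\ge\int f\,\dif\Gamma(P)$. As all these measures have mass one,
\begin{equation}\label{eq:cont}
\fP(H_N)\to P,\quad\cI(P)<\infty\qquad\Longrightarrow\qquad\fe(H_N)\to\Gamma(P).
\end{equation}
The same argument shows that $\Gamma$ is continuous on $\{\cI<\infty\}$. So $\cJ(q):=\inf\{\cI(P):\Gamma(P)=q\}$ is a good rate function.

If an open set contains $\Gamma(P)$, then by~\eqref{eq:cont} it contains $\fe(H)$ whenever $N$ is large and $\fP(H)$ lies in a suitable neighbourhood of $P$. This gives the lower bound of the LDP. If $\cJ>a$ on a closed set, then by~\eqref{eq:cont} and compactness $\fe(H)$ avoids this set whenever $N$ is large and $\fP(H)$ lies in a suitable neighbourhood of $\{\cI\le a\}$. This gives the upper bound.

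The minimiser of $\mathcal F_\beta$ has finite energy and entropy, and $\Gamma$ maps it to $p_\beta$. Together with uniqueness for $\beta=1$, this gives the claims on $\cJ$. The last two assertions follow because $p_1$ and $p_2$ have no atoms. The threshold $N_0$ is uniform because the sequence of ensembles is arbitrary.
\end{proof}

\section{DBM analysis: Proof of Proposition~\ref{prop:dbm}}\label{sec:dbm}

Realise $H_s$ by a matrix Brownian motion and set $x_j(\tau):=N\lambda_j(H_{\tau/N})$. At $\tau=1$ these points are almost surely distinct. From then on they form the non-colliding unique strong solution of
\[
\dif x_j=\sqrt2\,\dif b_j+\sum_{l\ne j}\frac{\dif\tau}{x_j-x_l},
\]
see~\cite[Section~4.3]{AGZ}. Define $x^\circ$ in the same way from $H^\circ$, and for $\tau\ge1$ drive both processes by the same Brownian motions. Let $y_i:=x_{i+1}-x_i$, $y_i^\circ:=x_{i+1}^\circ-x_i^\circ$ and $d_i:=y_i-y_i^\circ$.

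It suffices to show that for every $A$-admissible $\nu$ on path space the two fields at time $K$ are $\epsilon$-close with $\nu$-probability at least $1/2$, for some $K=K(A,\epsilon)$. Indeed, we may then take for $\nu$ the law conditioned on the bad event. At each fixed time, the law of either spectrum under $\nu$ lifts to an $A$-admissible law of matrices, so Proposition~\ref{prop:ll} applies.

Fix a small $\kappa>0$ and call $i$ a \emph{bulk index} if $\kappa N\le i\le(1-\kappa)N$. Divide the bulk indices into \emph{cells} $c$ of $R$ consecutive indices, and count the leftover indices as non-bulk. Let $\gamma_c$ be the quantile of $\mu$ for the first index of $c$, and set
\[
\ell_c:=\frac R{\rho(\gamma_c)},\qquad \mathrm{Irr}:=\frac1N\sum_c\Bigl|\sum_{i\in c}y_i-\ell_c\Bigr|.
\]
Define $\mathrm{Irr}^\circ$ analogously.

\begin{lemma}\label{lem:irr}
We have $\limsup_N\sup_{1\le\tau\le K}\E_\nu(\mathrm{Irr}+\mathrm{Irr}^\circ)\le\delta(R)$, where $\delta(R)\to0$ as $R\to\infty$ and $\delta$ depends only on $A,C_0,\kappa$.
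\end{lemma}

\begin{proof}
Let $\mu_N$ be the empirical spectral measure. Let $\mu_N^\ell$ be the law of $\lambda+\ell\mathcal C/N$, where $\lambda\sim\mu_N$ and $\mathcal C$ is standard Cauchy. Its density is $\pi^{-1}\Im m(E+\ii\ell/N)$. By~\eqref{eq:ll}, the expectation of $\Delta:=\|\mu_N^\ell-\mu\|_{L^1}$ tends to zero as $N\to\infty$ and then $\ell\to\infty$.

The end points of the cells cut $\R$ into at most $N/R+2$ intervals $I$. If $\lambda$ and $\lambda+\ell\mathcal C/N$ lie in different intervals, then either $|\mathcal C|>D$ or the latter point is within $D\ell/N$ of an end point. Hence
\[
\sum_I|\mu_N(I)-\mu(I)|\lesssim\Delta+D^{-1}+D\ell/R.
\]
When this sum is small, the end points are close to their quantiles, and $\mathrm{Irr}$ is at most $C_\kappa$ times the sum, up to $o(1)$. In any case $\mathrm{Irr}\le C_\kappa(1+\|H_{\tau/N}\|_2)$, which is bounded in $L^2(\nu)$. Choose first $\ell$ and $D$, and then $R$, large.
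\end{proof}

Let $\alpha_i:=\min(i,N-i)/N$ and $V:=N^{-1}\sum_i\alpha_i|d_i|$. Call a cell \emph{short} if its length is at most $2\ell_c$ in both configurations. Let $d_c^\pm$ be the sums over $c$ of the positive and negative parts of $d_i$.

\begin{lemma}\label{lem:diss}
For some $c_1=c_1(\kappa,R)>0$ and almost every $\tau\ge1$,
\[
\frac{\dif V}{\dif\tau}\le-c_1S,\qquad S:=\frac1N\sum_{c\ \mathrm{short}}d_c^+d_c^-.
\]
\end{lemma}

\begin{proof}
The noise cancels in $v:=x-x^\circ$, and
\[
\dot v_j=\sum_{l\ne j}Q_{jl}(v_l-v_j),\qquad Q_{jl}:=\frac1{(x_j-x_l)(x_j^\circ-x_l^\circ)}>0.
\]
Thus $\dot v_j=\sum_kC_{jk}d_k$, where $C_{jk}=\sum_{l>k}Q_{jl}$ for $j\le k$ and $C_{jk}=-\sum_{l\le k}Q_{jl}$ for $j>k$. Consequently $\dot d_i=\sum_kJ_{ik}d_k$ with $J_{ik}=C_{i+1,k}-C_{ik}$. Since $Q_{jl}$ decreases as $j$ moves away from $l$, we have $J_{ik}\ge0$ for $i\ne k$. Summation by parts and the concavity of $\alpha$ give
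\[
\sum_i\alpha_iJ_{ik}=-\sum_{j\le k<l}Q_{jl}\bigl[(\alpha_j-\alpha_{j-1})-(\alpha_l-\alpha_{l-1})\bigr]\le0.
\]
Therefore $N\dot V\le-2\sum_{i,k:\,d_id_k<0}\alpha_iJ_{ik}|d_k|$. If $i<k$ lie in the same short cell, then
\[
J_{ik}\ge Q_{i+1,k+1}-Q_{i,k+1}\ge\frac{y_i+y_i^\circ}{(2\ell_c)^3}\ge\frac{|d_i|}{(2\ell_c)^3}.
\]
The case $i>k$ is symmetric.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dbm}]
For $j\le N/2+1$ we have
\[
\sum_{i<j}\alpha_iy_i=\sum_{l<j}(\lambda_j-\lambda_l)\lesssim\sqrt{jN}\,\|H_{\tau/N}\|_2,
\]
and likewise at the upper edge. So $\E_\nu V(1)\lesssim1$, and the non-bulk indices contribute $O(\sqrt\kappa)$ to $\E_\nu V$.

On a short cell, $\sum_{i\in c}|d_i|=2\min(d_c^+,d_c^-)+|\sum_{i\in c}d_i|$. On any other cell, $\sum_{i\in c}|d_i|$ is at most three times the contribution of $c$ to $N(\mathrm{Irr}+\mathrm{Irr}^\circ)$. Hence
\[
\E_\nu V(\tau)\le C\sqrt\kappa+3\delta(R)+2(\E_\nu S(\tau))^{1/2}+o(1).
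\]
By Lemma~\ref{lem:diss}, $V$ decreases and $\int_1^K\E_\nu S\,\dif\tau\le C/c_1$. Averaging over $\tau$ and choosing $\kappa$, $R$, $K$ in this order makes $\E_\nu V(K)$ as small as we wish.

It remains to pass from gaps to fields. Let $\kappa',\delta'>0$ be arbitrary, and from now on define bulk indices using $\kappa'$. By the above and~\eqref{eq:macro}, with $\nu$-probability close to one we have $\sum_{\rm bulk}|d_i|\le\delta'N$ and $\max_{\rm bulk}|\lambda_i-\lambda_i^\circ|=o(1)$ at time $K$. Let $\Phi$ be a bounded Lipschitz function of $E$ and of finitely many linear statistics of $\xi$ with Lipschitz test functions supported in $[-L,L]$. Such functions determine the topology.

Match $E=\lambda_i+r/N$ with $E^\circ=\lambda_i^\circ+r/N$ for bulk $i$ and $0\le r<\min(y_i,y_i^\circ)$. This preserves Lebesgue measure and omits a set of measure $O(\delta'+\kappa'^{2/3})$. Discard also the energies at which either configuration has more than $k$ points in $[-L,L]$; their measure is $O(L/k)$. If $\sum_{|j-i|\le k}|d_j|\le\sqrt{\delta'}$, then the two values of $\Phi$ differ by $O(k\sqrt{\delta'})+o(1)$. There are only $O(k\sqrt{\delta'}N)$ other indices $i$. For each of them, both configurations are empty on $[-L,L]$ except for a set of $r$ of measure $3L$. So the integrals of $\Phi$ against the two fields differ by $O(\kappa'^{2/3}+L/k+Lk\sqrt{\delta'})$, which is arbitrarily small.
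\end{proof}

\section{Removal of the Gaussian component: Proof of Proposition~\ref{prop:comp}}\label{sec:comp}

\subsection{Smooth observables}
We first reduce to observables of the form
\begin{equation}\label{eq:F}
F=N\Psi_0(F_1/N,\dots,F_n/N),\qquad F_j=N\int\phi_j(E,\bm m(E))\,\dif E,
\end{equation}
where $\bm m(E):=(m(E+\zeta_r/N))_{r\le k}$. Here $\Psi_0$ and $\phi_j$ are fixed, smooth and compactly supported, and $\phi_j$ vanishes for $|E|>2$. The points $\zeta_r$ consist of $\ii N^{l/100}$ for $l=0,\dots,100$, together with finitely many fixed points with $\Im\zeta_r\ge1$.

\begin{lemma}\label{lem:approx}
For every $\epsilon>0$ there is an $F$ as in~\eqref{eq:F} such that $|F(H)/N-\Psi(\fP(H))|\le\epsilon$ for all $N$ and all symmetric matrices $H$.
\end{lemma}

\begin{proof}
By the Stone-Weierstrass theorem on $\mathcal M$, it suffices to approximate $\int\Phi(E,\xi_E)\,\dif E$ for bounded continuous $\Phi$. The function $\mathfrak m_E(\zeta):=m(E+\zeta/N)$ is the Stieltjes transform of $\xi_E$. Such functions with $|\mathfrak m(\ii)|\le2T$ form a precompact set for locally uniform convergence. On its closure the point configuration depends continuously on $\mathfrak m$, and the evaluations at points with $\Im\zeta\ge1$ separate points. So on this set $\Phi$ is uniformly approximated by a polynomial in $E$ and the real and imaginary parts of finitely many evaluations.

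Multiply this polynomial by smooth cutoffs near $E=\pm2$ and at level $T$ in each $|\mathfrak m(\ii N^{l/100})|$. By (S2), the latter cutoffs act only on a set of $E$ of measure $O(1/T)$. On the remaining support all other evaluations are bounded by (S1), so they can be cut off without any effect.
\end{proof}

Fix $F$ as in~\eqref{eq:F}. From now on all resolvents refer to $H_s$. Let $\partial_{ab}$ be the derivative in the direction $N^{-1/2}(\bm e_a\bm e_b^T+\bm e_b\bm e_a^T)$. Put $\phi:=\sum_j(\partial_j\Psi_0)\phi_j$, with the coefficients frozen at the current matrix, and write its differential in $\bm m$ as $\Re\sum_r\phi^r\dif m_r$. With $G^r:=G(E+\zeta_r/N)$ and $\dot G:=G^2/N$, we have
\begin{equation}\label{eq:M}
F'_{ab}:=\partial_{ab}F=2\sqrt NM_{ab},\qquad M:=-\Re\sum_r\int\phi^r\dot G^r\,\dif E.
\end{equation}
The matrix $M$ commutes with $H_s$, and $\|M\|\lesssim1$. Up to the term containing $\nabla^2\Psi_0$, whose average over $a,b$ is $O(1/N)$ in absolute value, $\partial_{ab}^2F$ equals
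\begin{equation}\label{eq:F2}
F''_{ab}:=\int\Bigl[2\Re\sum_r\phi^r\bigl(\dot G^r_{aa}G^r_{bb}+\dot G^r_{bb}G^r_{aa}+2\dot G^r_{ab}G^r_{ab}\bigr)+4\nabla^2\phi\bigl[\dot{\bm G}_{ab},\dot{\bm G}_{ab}\bigr]\Bigr]\dif E,
\end{equation}
where $\dot{\bm G}_{ab}:=(\dot G^r_{ab})_r$. Define
\[
\fa:=\av_{a,b}F''_{ab},\qquad\sigma^2:=\av_{a,b}(F'_{ab})^2=4\br{M^2},\qquad\fd:=\fa+\sigma^2.
\]
Gaussian integration by parts gives
\begin{equation}\label{eq:der}
\frac{\dif}{\dif s}\frac1N\log\E e^{F(H_s)}=\frac N4\,\E_\nu\fd+O(1),\qquad\frac{\dif\nu}{\dif\Prob}:=\frac{e^{F(H_s)}}{\E e^{F(H_s)}}.
\end{equation}
This $\nu$ is admissible. It therefore suffices to show that $\E_\nu\fd\to0$ along any sequence $s\le K/N$.

\subsection{Resampling one entry}
Draw $H_s$ from $\nu$ and choose a pair $a\ne b$ uniformly. Let $H_s'$ be obtained by replacing the entries $(a,b)$ and $(b,a)$ by an independent sample from their original law. Set $h:=\sqrt N(H_s'-H_s)_{ab}$ and $\delta F:=F(H_s')-F(H_s)$. The variable $h$ is tight.

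\begin{lemma}\label{lem:flip}
The quantities $\fa$ and $\sigma$ are bounded, and in probability:
\begin{itemize}
\item[(i)] $\delta F-hF'_{ab}-\frac12h^2F''_{ab}\to0$;
\item[(ii)] $\fd(H_s')-\fd(H_s)\to0$;
\item[(iii)] $F''_{ab}-\fa\to0$;
\item[(iv)] the conditional law of $(h,F'_{ab})$ given $H_s$ has vanishing distance from that of $(X'-X,\sigma g)$, where $X,X'\sim\varpi$ and $g\sim\mathcal N(0,1)$ are independent.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:comp}]
Let $\psi(y):=e^{y/2}ye^{-y^2}$, a bounded Lipschitz function. The product $e^{F(H_s)}\psi(\delta F)$ changes sign when $H_s$ and $H_s'$ are interchanged, and under $\Prob$ these two matrices are exchangeable. Hence
\[
\E_\nu\bigl[\psi(\delta F)\,(\fd(H_s)+\fd(H_s'))\bigr]=0.
\]
Along a subsequence, $\varpi$ converges to a law of variance one. With $h=X'-X$ for this limit law, Lemma~\ref{lem:flip} gives
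\[
\E_\nu[\fd\,\mathcal T(\fa,\sigma)]\to0,\qquad\mathcal T(\fa,\sigma):=\E_{h,g}\,\psi\bigl(h\sigma g+\tfrac12h^2\fa\bigr).
\]
The factor $e^{y/2}$ in $\psi$ shifts the mean of the Gaussian variable $h\sigma g+h^2\fa/2$ to $h^2(\fa+\sigma^2)/2$. The remaining factor $ye^{-y^2}$ is odd and positive for $y>0$. Since $h\ne0$ with positive probability, the continuous function $\mathcal T$ has the sign of $\fa+\sigma^2=\fd$ and vanishes only when $\fd$ does. As $\fa$ and $\sigma$ are bounded, we get $\E_\nu|\fd|\to0$. The claim follows from~\eqref{eq:der} and Lemma~\ref{lem:approx}.
\end{proof}

For part (iii) we need the following uniform form of quantum ergodicity, proven in Section~\ref{sec:comm}.

\begin{lemma}\label{lem:que}
Let $\bm u_i$ be the eigenvectors of $H_s$ and $D_{ij}:=\bm u_i^TD\bm u_j$. For fixed $R$ and admissible $\nu$,
\[
\sup_D\frac1N\sum_{|\lambda_i-\lambda_j|\le R/N}D_{ij}^2\to0\quad\text{in $\nu$-probability},
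\]
where $D$ runs over the real diagonal matrices with $\|D\|\le2$ and $\br D=0$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:flip}]
Call $E\in[-2,2]$ \emph{active} if $|\bm m(E)|\le C_1$. By (S3), if $C_1$ is large, then inactive energies contribute neither to $F_j(H_s)$ and its derivatives nor to $F_j(H_s')$. Set
\[
g_a:=|G(E+\ii/N)|_{aa},\qquad v_a:=\Im G_{aa}(E+\ii/N),\qquad\varkappa:=g_ag_b/N,
\]
where $|G|$ is the operator absolute value. For $|\Re\zeta|\le R$ and $|\Im\zeta|\ge1/2$, both $|G|$ and $|\dot G|$ at $E+\zeta/N$ are bounded by $C_R|G(E+\ii/N)|$ as operators.

We have $g_a\lesssim1+\sum_{2^j\le N}\Im G_{aa}(E+\ii2^j/N)$. Proposition~\ref{prop:ll} and the definition of activity therefore give
\begin{equation}\label{eq:g}
\E_\nu\int_{-2}^2\av_ag_a^p\,\dif E\lesssim(\log N)^2,\qquad\av_ag_a\lesssim N^{1/100}\log N\quad\text{for active $E$}.
\end{equation}

\emph{Proof of (i).} We may assume that $h$ is bounded. The Stieltjes transform $m'$ of $H_s'$ is given by
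\[
m'-m=-\frac1N\partial_z\log\Bigl[\Bigl(1+\frac{hG_{ab}}{\sqrt N}\Bigr)^2-\frac{h^2G_{aa}G_{bb}}N\Bigr].
\]
For small $\varkappa$ it follows that
\begin{equation}\label{eq:stab}
|m'-m|(E+\zeta/N)\le C_R\sqrt\varkappa,\qquad|\Re\zeta|\le R,\quad|\Im\zeta|\ge1/2.
\end{equation}
It also follows that $\phi_j(E,\bm m')$ differs from its second order Taylor polynomial in $h$ by $O(\varkappa^{3/2})$. If $\varkappa$ is not small, this difference is $O(1+\sqrt\varkappa+\varkappa)=O(\varkappa)$. In both cases it is $O(\varkappa^q)$ with $q:=(1+p)/2=1+1/80$.

By Cauchy-Schwarz, $(\av_ag_a^q)^2\le\av_ag_a\cdot\av_ag_a^p$. So by~\eqref{eq:g} the expected Taylor remainder of $F_j$ is at most
\[
CN\,\E_\nu\int_{\rm active}\av_{a,b}\varkappa^q\,\dif E\lesssim N^{-1/80+1/100}(\log N)^3\to0.
\]
The first two derivatives of $F_j$ are tight by~\eqref{eq:M}, \eqref{eq:F2} and~\eqref{eq:ll}. Hence the increments of $F_j$ are tight, and the nonlinearity of $\Psi_0$ contributes only $o(1)$.

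\emph{Proof of (ii) and of boundedness.} Write $x_j=N(\lambda_j-E)$. Averaging~\eqref{eq:F2} over $a,b$ produces $m(E+\zeta_r/N)$ and sums $\sum_j\prod_l(x_j-\zeta^{(l)})^{-1}$ with two, three or four factors, where each $\zeta^{(l)}$ is some $\zeta_r$ or $\overline{\zeta_r}$. These sums are divided differences of $\mathfrak m_E$, and they are bounded for active $E$. Thus $\fa$ is bounded, and $\sigma$ is bounded because $\|M\|$ is.

Similarly, by~\eqref{eq:M}, $\sigma^2$ is a finite linear combination of
\[
\iint\phi^r(E)\,\phi^{r'}(E+y/N)\sum_j\frac{\dif E\,\dif y}{(x_j-\zeta_r)^2(x_j-\zeta_{r'}-y)^2}
\]
and of the analogous expressions with complex conjugates. Integrating for each $j$ separately shows that the region $|y|>R$ contributes $O(1/R)$.

By~\eqref{eq:g}, $\varkappa\to0$ in probability for uniformly chosen $E$. By~\eqref{eq:stab} and Cauchy's formula, the values and divided differences of $\mathfrak m_E$ that occur in $\fa$ and in the region $|y|\le R$ then change by $o(1)$ under resampling. So do the coefficients $\partial_j\Psi_0$. Bounded convergence, followed by $R\to\infty$, proves (ii).

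\emph{Proof of (iii).} It suffices to show that $\av_b\av_a|F''_{ab}-\av_{a'}F''_{a'b}|\to0$, since $F''_{ab}$ is symmetric in $a$ and $b$. For fixed $b$, the inner average equals $\av_aD_{aa}F''_{ab}$ for some $D=D^{(b)}$ as in Lemma~\ref{lem:que}. We estimate the terms of~\eqref{eq:F2} in turn.

The terms with diagonal resolvent entries give integrals over active $E$ of $|\br{D\dot G^r}||G^r_{bb}|$ and of $v_b|\br{DG^r}|$. Lemma~\ref{lem:que} implies that $N^{-1}\sum_i|\bm u_i^TD\bm u_i|\to0$ uniformly in $D$. Hence $\br{D\dot G^r}\to0$ in $L^1(\dif E)$, and $\br{DG^r}\to0$ in measure by (S2). The factors $G^r_{bb}$ and $v_b$ are bounded in $L^p$ by~\eqref{eq:ll} and (S1), and $\br{D\dot G^r}$ is bounded for active $E$. Finally $|\br{DG^r}|\le2\av_a|G^r_{aa}|$. The active energies where $\av_a|G^r_{aa}|>T$ contribute $O(T^{1-p})$ in expectation, because $\av_bv_b\lesssim1$ there. By H\"older's inequality both terms vanish in the limit.

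The other terms have the form $K_{ab}K'_{ab}$, where $K$ and $K'$ are among $G^r$, $\dot G^r$ and their conjugates. Let $\Pi_E$ be the spectral projection of $H_s$ onto $[E-R/N,E+R/N]$. Deterministically,
\[
\int\av_{a,b}|K_{ab}|^2\,\dif E\lesssim1,\qquad\int\av_{a,b}|(K-K\Pi_E)_{ab}|^2\,\dif E\lesssim1/R.
\]
So up to an error $O(R^{-1/2})$ we may insert $\Pi_E$ in both factors. This leaves
\[
N^{-1}\bigl|(K\Pi_ED\Pi_EK')_{bb}\bigr|\lesssim v_b\|\Pi_ED\Pi_E\|.
\]
The last norm is at most $2$, and it tends to zero in $L^2(\dif E)$, uniformly in $D$, by Lemma~\ref{lem:que}. H\"older's inequality, followed by $R\to\infty$, completes the proof of (iii).

\emph{Proof of (iv).} We check~\eqref{eq:comm} for a constant multiple of $M$. Let $g$ be bounded and Lipschitz. In $\br{Mg(H_s)}$, computed from~\eqref{eq:M}, we may replace $g(\lambda_j)$ by $g(E)$ at a cost $O(N^{-1}\log N)$. Since $\br{\dot G^r}=N^{-1}\partial_Em(E+\zeta_r/N)$, what remains is
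\[
-\frac1N\int g(E)\Bigl[\frac{\dif}{\dif E}\phi(E,\bm m(E))-(\partial_E\phi)(E,\bm m(E))\Bigr]\dif E=O(1/N).
\]
By~\eqref{eq:macro}, $\sup_g|\br{Mg(W)}|\to0$. Next, $M$ commutes with $g(H_s)$. Taking $g(x)=x$ on the spectrum of $W$, whose norm is tight, \eqref{eq:macro} gives $\|[W,M]\|_2\to0$. By~\eqref{eq:ent}, the event of Theorem~\ref{thm:comm} has $\nu$-probability $1-o(1)$. The claim follows since $\|\sqrt sU\|_2\to0$.
\end{proof}

\section{Eigenvector estimates: Proof of Theorem~\ref{thm:comm} and Lemma~\ref{lem:que}}\label{sec:comm}

We use the following standard properties of Wigner matrices with bounded moments.
\begin{itemize}
\item[(W1)] Suppose that the entries of several Wigner matrices form i.i.d.\ centred vectors with identity covariance. Then the matrices have bounded norms with high probability and converge jointly to free semicircular elements, since Wigner's moment computation only involves the covariances. A Wigner matrix is also asymptotically free from bounded deterministic matrices~\cite[Section~5.4]{AGZ}.
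\item[(W2)] For every interval $I$, $\max_{a,b}|\bm 1_I(W)_{ab}-\mu(I)\delta_{ab}|\to0$ in probability. This follows from the entrywise semicircle law~\cite{EYbook}.
\item[(W3)] If $w,w'$ are free semicircular elements and $\tilde w=qw+\sqrt{1-q^2}\,w'$, then $\tau(U_n(w)U_{n'}(\tilde w))=q^n\delta_{nn'}$, where $U_n$ are the orthonormal polynomials of $\mu$~\cite{Biane}.
\end{itemize}

\begin{lemma}\label{lem:conc}
If $\Phi$ is bounded by $L$ and $L$-Lipschitz for $\|\cdot\|_2$, then $\Prob(|\Phi(W)-\E\Phi(W)|>\epsilon)\le e^{-cN^2}$ for large $N$, with $c=c(L,\epsilon,C_0)>0$.
\end{lemma}

\begin{proof}
Set the diagonal and all entries with $|X_{ab}|>T$ to zero. For large $T$, Chernoff's bound shows that this changes $W$ arbitrarily little in $\|\cdot\|_2$, outside an event of probability $e^{-cN^2}$. After truncation, changing $\epsilon'N^2$ entries changes $\Phi$ by $O(LT\sqrt{\epsilon'})$. The claim follows from concentration of product measures in the Hamming distance.
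\end{proof}

\subsection{A Lipschitz measure of non-Gaussianity}
For $\eta>0$ choose finitely many smooth $f_k\ge0$ with $\sum_kf_k^2=1$ and $\sum_k|f_k(x)-f_k(y)|^2\le C|x-y|^2/\eta^2$. We take each $f_k$ supported in an interval of length $2\eta$, with bounded overlaps, except for two that are supported in $|x|\ge3$. Define
\[
\cQ_WZ:=\sum_kf_k(W)Zf_k(W),\qquad\sd(W,W')^2:=\sum_k\|f_k(W)-f_k(W')\|_2^2.
\]
Expanding in the two eigenbases gives $\sd(W,W')\le C\|W-W'\|_2/\eta$. For $\|Z\|\le1$, Cauchy-Schwarz gives $\|\cQ_WZ\|\le1$ and $\|\cQ_WZ-\cQ_{W'}Z\|_2\le2\sd(W,W')$.

\begin{proof}[Proof of Lemma~\ref{lem:que}]
For fixed $D$, freeness gives
\[
\E\br{D\cQ_WD}=\br{D^2}\sum_k\Bigl(\int f_k\,\dif\mu\Bigr)^2+o(1)\le C\eta.
\]
By Lemma~\ref{lem:conc} and a union bound over a net of $e^{O(N)}$ diagonal matrices, $\sup_D\br{D\cQ_WD}\le2C\eta$ outside an event of probability $e^{-cN^2}$. By~\eqref{eq:ent} and~\eqref{eq:macro}, the same bound holds for $H_s$ up to $o(1)$, with $\nu$-probability $1-o(1)$. Now $\br{D\cQ_{H_s}D}=N^{-1}\sum_{i,j}D_{ij}^2\sum_kf_k(\lambda_i)f_k(\lambda_j)$. The inner sum is non-negative, and it is at least $1/2$ for $|\lambda_i-\lambda_j|\le R/N$. Let $\eta\to0$.
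\end{proof}

Fix a small $\epsilon>0$ and a $1$-Lipschitz function $\Theta\colon\R^2\to[-1,1]$. With $g$ standard normal, set
\begin{align*}
\mathrm{Dev}(W,Y)&:=\av_{a,b}\bigl[\Theta(\sqrt NW_{ab},\sqrt NY_{ab})-\E_g\Theta(\sqrt NW_{ab},\|Y\|_2\,g)\bigr],\\
\cG(W)&:=\sup_{Z=Z^T,\ \|Z\|\le1}\Bigl[|\mathrm{Dev}(W,\cQ_WZ)|-\frac1\epsilon\sum_k|\br{f_k(W)^2Z}|\Bigr].
\end{align*}
The function $\mathrm{Dev}$ is Lipschitz for $\|\cdot\|_2$ in both arguments. Hence $0\le\cG\le2$ and
\begin{equation}\label{eq:lip}
|\cG(W)-\cG(W')|\le C\epsilon^{-1}\sd(W,W')+C\|W-W'\|_2\le\frac C{\epsilon\eta}\|W-W'\|_2.
\end{equation}
We work with a parameter $t\ll1$ and three energy scales proportional to it:
\begin{equation}\label{eq:par}
\eta_1:=\lceil\epsilon^{-3}t^{-1}\rceil^{-1},\qquad\eta:=\epsilon^4\eta_1,\qquad\eta_2:=\epsilon^{-22}t.
\end{equation}
In this section, constants without a subscript do not depend on $\epsilon$ or $t$.

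\begin{proposition}\label{prop:G}
If $t$ is small enough in terms of $\epsilon$ and $C_0$, then $\limsup_N\E\cG(W)\le C\epsilon$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:comm}]
By Proposition~\ref{prop:G} and Lemma~\ref{lem:conc}, $\cG(W)\le C\epsilon$ outside an event of probability $e^{-cN^2}$. Let $Y$ satisfy~\eqref{eq:comm}. Since $0\le1-\sum_kf_k(x)f_k(y)\le C|x-y|/\eta$, we have $\|\cQ_WY-Y\|_2\le C\delta/\eta$. Moreover $\sum_k|\br{f_k(W)^2Y}|\le C\delta/\eta$, by~\eqref{eq:comm} with $g$ proportional to $\sum_k\pm f_k^2$. Taking $Z=Y$ and $\delta=\epsilon^2\eta$ gives $|\mathrm{Dev}(W,Y)|\le C\epsilon$.

Outside another such event, the empirical law of the $X_{ab}$ is close to $\varpi$ and $\|W\|_2\le2$. All measures involved then have bounded second moments, so finitely many test functions $\Theta$ suffice.
\end{proof}

\subsection{Matrices with a Gaussian component}

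\begin{lemma}\label{lem:gauss}
Let $\widetilde W=V+\sqrt tU$, where $V$ is a Wigner matrix with entry variance $(1-t)/N$ and bounded moments, independent of the GOE matrix $U$. Then $\limsup_N\E\cG(\widetilde W)\le C\epsilon$.
\end{lemma}

\begin{proof}
Divide the indices into $1/\eta_1$ consecutive blocks $\beta$ of sizes $n_\beta=\eta_1N+O(1)$. Let $\Pi_\beta$ be the corresponding spectral projections of $\widetilde W$. Let $\overline W$ be obtained from $\widetilde W$ by replacing the eigenvalues in each block by their mean. Condition on $V$, on the eigenvalues, and on the coset of the eigenvector matrix $O$ modulo $\prod_\beta SO(n_\beta)$. Then $O=O_0S$ with $O_0$ fixed, and $S$ has density proportional to
\[
\exp\Bigl(\frac{N^2}{2t}\br{(\widetilde W-\overline W)V}\Bigr)
\]
with respect to Haar measure.

The exponent has Haar mean zero. By Jensen's inequality, the entropy $\mathcal D$ of this law relative to Haar measure is at most the conditional mean of the exponent. Asymptotically $\widetilde W-\overline W=u(\widetilde W)$, where $u(x)$ is $x$ minus its $\mu$-average over the quantile interval containing $x$. We have $\int xu\,\dif\mu=\int u^2\,\dif\mu\le C\eta_1^2$, because $1/\rho$ is integrable. By (W1), $V-(1-t)\widetilde W$ is asymptotically centred and free from $\widetilde W$. Hence, for large $N$,
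\begin{equation}\label{eq:D}
\E\mathcal D\le CN^2\eta_1^2/t.
\end{equation}

The following properties depend only on the conditioning and hold with probability $1-o(1)$. The spectrum lies in $(-3,3)$, and each interval of length $4\eta$ contains at most $C\eta N$ eigenvalues. Moreover $\|\widetilde W-\overline W\|_2\le C\eta_1$, and $(\Pi_\beta)_{ab}=\eta_1\delta_{ab}+o(1)$ uniformly by (W2).

For $\|Z\|\le1$, the matrix $O^T(\cQ_{\widetilde W}Z)O$ has norm at most one, and its $(i,j)$ entry vanishes for $|\lambda_i-\lambda_j|>2\eta$. Removing its entries between different blocks is a change of bounded norm and of rank at most $C\eta N/\eta_1$. Subtracting a multiple of the identity in each block to make it traceless is a further change, whose squared $\|\cdot\|_2$-norm is at most
\[
\sum_\beta|\br{\Pi_\beta Z}|\le\sum_k|\br{f_k(\widetilde W)^2Z}|+C\eta/\eta_1.
\]
The resulting matrix lies in the set $\mathcal L$ of symmetric block-diagonal matrices with traceless blocks, norm at most $2$, and the same band structure. Since $C\sqrt y-y/\epsilon\le C^2\epsilon$ for $y\ge0$, we obtain
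\[
\cG(\widetilde W)\le\sup_{L\in\mathcal L}|\mathrm{Dev}(\overline W,O_0SLS^TO_0^T)|+C\epsilon.
\]

Fix $L\in\mathcal L$ and let $S$ be Haar distributed. For $a\ne b$, the $(a,b)$ entry of $O_0SLS^TO_0^T$ is a sum over $\beta$ of independent terms $(S_\beta^T\bm p)^TL_\beta S_\beta^T\bm q$. Here $|\bm p|^2$ and $|\bm q|^2$ equal $\eta_1+o(1)$, and $\bm p^T\bm q=o(1)$. The component of $\bm q$ along $\bm p$ contributes $o(N^{-1/2})$, because $L_\beta$ is traceless. The rest is a bilinear form in a uniform orthonormal pair. Conditioning on the first vector shows that $\sqrt N$ times this form is asymptotically normal with variance $N^{-1}\Tr L_\beta^2$. So $\sqrt N$ times the entry is asymptotically $\mathcal N(0,\|L\|_2^2)$, and the Haar mean of $\mathrm{Dev}$ is $o(1)$, uniformly in $L$.

As a function of $S$, $\mathrm{Dev}$ is $CN^{-1/2}$-Lipschitz in the Hilbert-Schmidt metric. By concentration on products of special orthogonal groups~\cite[Theorem~5.17]{Meckes}, it exceeds $\epsilon$ in absolute value with Haar probability at most $e^{-c\epsilon^2\eta_1N^2}$. The set $\mathcal L$ has dimension at most $C\eta N^2$, so it has an $\epsilon$-net of size $(C/\epsilon)^{C\eta N^2}$. By~\eqref{eq:par}, the supremum over $\mathcal L$ is at most $C\epsilon$ outside a set of Haar measure $e^{-c\epsilon^2\eta_1N^2/2}$. By~\eqref{eq:ent} and~\eqref{eq:D}, the true probability of this set is at most $C\eta_1/(\epsilon^2t)+o(1)\le C\epsilon+o(1)$.
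\end{proof}

\subsection{Sparse resampling acts like Gaussian noise}
By~\eqref{eq:lip} we may assume that $W$ has zero diagonal. Resample each entry $e=(a,b)$, $a<b$, independently with probability $t$. The result has the same law as $W$ and equals $qW+\Xi$, where $q:=1-t$. Given $W$, the normalised entries $\xi_e$ of $\Xi$ are independent and centred, with variance $t+tqX_e^2$. Let $\Xi^{\rm G}$ be conditionally Gaussian with the same variances. Up to its diagonal, $qW+\Xi^{\rm G}$ has the form required in Lemma~\ref{lem:gauss}. To prove Proposition~\ref{prop:G}, it thus remains to show that
\begin{equation}\label{eq:goal}
\limsup_N\,\bigl|\E\cG(qW+\Xi)-\E\cG(qW+\Xi^{\rm G})\bigr|\le C\epsilon.
\end{equation}

Partition $\R$ into intervals $I_l$, of length $\eta_2$ on $[-3,3]$, and two half-lines. Define the orthogonal projection $\cP Z:=\sum_l\bm 1_{I_l}(W)Z\bm 1_{I_l}(W)$ on symmetric matrices, and let $\cP^\perp:=1-\cP$. With $r:=\sqrt{1-q^2}$ and an independent GOE matrix $U$, put
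\[
\varphi(Z):=\E_U\,\cG(qW+\cP Z+r\cP^\perp U).
\]
The next two lemmas prove~\eqref{eq:goal}. The first says that only $\cP\Xi$ matters, and the second that $\cP\Xi$ is nearly Gaussian.

\begin{lemma}\label{lem:off}
For $Z=\Xi$ and for $Z=\Xi^{\rm G}$ we have $\limsup_N|\E\cG(qW+Z)-\E\varphi(Z)|\le C\epsilon$.
\end{lemma}

\begin{proof}
Let $\widetilde W:=qW+Z$ and $\widetilde W':=qW+\cP Z+r\cP^\perp U$. Since $\E\|\widetilde W-\widetilde W'\|_2\le C\sqrt t$, by~\eqref{eq:lip} it suffices to show that $\lim\E\,\sd(\widetilde W,\widetilde W')^2\le C\epsilon^4$. By (W1), in both cases $(W,Z/r,U)$ converges to a free semicircular triple. So we may compute the limit with $Z=rU'$ for another independent GOE matrix $U'$.

In that case $\widetilde W$ and $\widetilde W'$ are i.i.d.\ given $W$ and $\cP U'$. Let $\tilde\lambda_i,\tilde{\bm u}_i$ be the eigenvalues and eigenvectors of $\widetilde W$. Let $\widetilde E_{ij}$ be the symmetrisation of $\tilde{\bm u}_i\tilde{\bm u}_j^T$, normalised in the Hilbert-Schmidt norm $|\cdot|$. The derivative of $f_k$ at $\widetilde W$ is diagonal in this basis, and its eigenvalues are the divided differences of $f_k$. The Gaussian Poincar\'e inequality in $\cP^\perp U'$ therefore gives
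\[
\E\,\sd(\widetilde W,\widetilde W')^2\le\frac{Ct}{N^2}\,\E\sum_{i\le j}\frac{|\cP^\perp\widetilde E_{ij}|^2}{\eta^2+(\tilde\lambda_i-\tilde\lambda_j)^2}.
\]

The terms with $i=j$ are negligible. Pairs whose eigenvalues lie in different intervals $I_l$ contribute at most $Ct/\sqrt{\eta\eta_2}$ in the limit. If $\tilde\lambda_i,\tilde\lambda_j\in I_l$ and $i\ne j$, then $|\cP^\perp\widetilde E_{ij}|^2\le\theta_i+\theta_j$, where $\theta_i:=1-|\bm 1_{I_l}(W)\tilde{\bm u}_i|^2$. These pairs contribute at most $C(t/\eta)\lim\E\av_i\theta_i$.

The last limit is the probability that $x$ and $y$ lie in different intervals, where $(x,y)$ has the law $\sum_nq^nU_n(x)U_n(y)\mu(\dif x)\mu(\dif y)$ from (W3). In the variables $x=2\cos\vartheta$, $y=2\cos\vartheta'$, summing the series shows that this law has density at most $Ct/(t^2+(\vartheta-\vartheta')^2)$. So $|x-y|>Rt$ has probability at most $C/R$. Also, $x$ is within $Rt$ of an end point of some $I_l$ with probability at most $CRt/\eta_2$. Optimising over $R$ gives $\lim\E\av_i\theta_i\le C\sqrt{t/\eta_2}$. The total is at most $C(t/\eta)\sqrt{t/\eta_2}\le C\epsilon^4$.
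\end{proof}

The last step is a central limit theorem for Lipschitz functions in dimension of order $N^2$. The idea of expanding a Gaussian smoothing in Hermite polynomials is taken from Bonis~\cite{Bonis}.

\begin{lemma}\label{lem:clt}
If $t$ is small enough, then $\limsup_N|\E\varphi(\Xi)-\E\varphi(\Xi^{\rm G})|\le\epsilon$.
\end{lemma}

\begin{proof}
Condition on $W$. Let $E_e:=(\bm e_a\bm e_b^T+\bm e_b\bm e_a^T)/\sqrt2$, $\bm v_e:=\cP E_e$ and $P_{ee'}:=\Tr\bm v_e\bm v_{e'}$. By (W2), with probability $1-o(1)$ we have $P_{ee}\le C\eta_2$, $\Tr\cP\le C\eta_2N^2$ and $\max_{e\ne e'}|P_{ee'}|=o(1)$. Since $\sum_{e'}P_{ee'}^2\le1$,
\begin{equation}\label{eq:P3}
\sum_{e,e'}|P_{ee'}|^3\le C\eta_2^3N^2.
\end{equation}

Regard $\varphi$ as a function of $\xi:=\sum_e\xi_eE_e=\sqrt{N/2}\,\Xi$. It depends only on $\cP\xi$, and by~\eqref{eq:lip} it is $C_\epsilon/(tN)$-Lipschitz in the Hilbert-Schmidt norm. Suppose that we modify the $\xi_e$ by independent centred errors of average variance at most $\delta t$. Then $\E\varphi$ changes by at most
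\[
\frac{C_\epsilon}{tN}\sqrt{\eta_2\,\delta t\,N^2}\le C_\epsilon'\sqrt\delta.
\]
We fix $\delta=\delta(\epsilon)$ so that this is much smaller than $\epsilon$.

Let $\pi_e$ be the law of $X'-X_e$, with $X'\sim\varpi$, restricted to $[-T,T]$. For $T=T(\delta,C_0)$ large and $t$ small, such a modification turns $\xi_e$ into the value at time $t$ of the compensated compound Poisson process with jump measure $\pi_e$. Indeed, the variance of the error is at most $Ct\,\E'[(X'-X_e)^2(\bm 1_{|X'-X_e|>T}+t)]$, where $\E'$ is the expectation over $X'$. Likewise, it turns $\xi_e^{\rm G}$ into the value at time $t$ of a Brownian motion with variance $\int h^2\pi_e(\dif h)$ per unit time. At the same cost we may replace $\varphi$ by $\bar\varphi(z):=\E\varphi(z+\sqrt{\delta t}\,g)$, where $g$ is a standard Gaussian vector in the space of symmetric matrices.

Interpolating in time between the two processes, it suffices to bound $t\sup_z|\mathcal R(z)|$, where
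\[
\mathcal R(z):=\sum_e\int\Bigl[\bar\varphi(z+h\bm v_e)-\bar\varphi(z)-h\,\partial_{\bm v_e}\bar\varphi(z)-\tfrac12h^2\partial_{\bm v_e}^2\bar\varphi(z)\Bigr]\pi_e(\dif h)
\]
is the difference of their generators. Set $g_e:=\Tr(\bm v_eg)/\sqrt{\delta t}$. The Cameron-Martin formula gives
\begin{gather*}
\mathcal R(z)=\E\Tr\Bigl[\nabla\varphi(z+\sqrt{\delta t}\,g)\sum_e\mathcal R_e\bm v_e\Bigr],\\
\mathcal R_e:=\int\int_0^h\Bigl(e^{yg_e-y^2P_{ee}/(2\delta t)}-1-yg_e\Bigr)\dif y\,\pi_e(\dif h).
\end{gather*}
The integrands for $(e,y)$ and $(e',y')$ have covariance $e^\gamma-1-\gamma$, where $\gamma=yy'P_{ee'}/(\delta t)=O_\epsilon(1)$. Hence $|\E\mathcal R_e\mathcal R_{e'}|\le C_\epsilon P_{ee'}^2/t^2$. By~\eqref{eq:P3},
\[
t|\mathcal R(z)|\le\frac{C_\epsilon}N\Bigl(\sum_{e,e'}P_{ee'}\,\E\mathcal R_e\mathcal R_{e'}\Bigr)^{1/2}\le C_\epsilon'\sqrt t.
\]
This is smaller than $\epsilon/2$ for small $t$.
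\end{proof}

\appendix
\section{Local law under a change of measure}\label{app}

\begin{proof}[Proof of Proposition~\ref{prop:ll}]
Put $\omega:=z+m(z)$, and let
\[
\mathrm{ch}(u,v):=\frac{|u-v|}{\sqrt{1+|u|^2}\sqrt{1+|v|^2}}
\]
be the chordal metric, which is invariant under $u\mapsto-1/u$.

\emph{Step 1: Schur complement.} We claim that for $1/2\le\ell\le2N$ and $z=E+\ii\ell/N$,
\begin{equation}\label{eq:schur}
\E_\nu\int_{-4}^4\av_a\mathrm{ch}(G_{aa},-1/\omega)\,\dif E\lesssim\ell^{-1/8}.
\end{equation}
A given row of $W$ may be very atypical under $\nu$, but this cannot persist while we delete many rows. Draw $J:=\lceil\ell^{1/2}\rceil$ distinct indices $a_1,\dots,a_J$ uniformly, independently of $W$. Let $W_j$ be $W$ with the rows and columns $a_1,\dots,a_j$ deleted. By the chain rule, there is a $j$ for which the conditional relative entropy $\mathcal D$ of $W_{j-1}$ given $W_j$ has expectation at most $AN/J$. Here and below the expectation includes the indices.

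Put $a:=a_j$, and let $\bm w$ be the $a$-th column of $W_{j-1}$ without its diagonal entry. The function
\[
Z(z):=\bm w^T(W_j-z)^{-1}\bm w-N^{-1}\Tr(W_j-z)^{-1}
\]
is the Stieltjes transform of a signed measure $\varsigma$ of total variation at most $1+\|W\|^2$. Cut $\R$ into intervals $I$ of length $\ell^{1/2}/N$. Moving the mass of $\varsigma$ to their centres gives
\[
\|\Im Z\|_{L^1(\dif E)}\lesssim\sum_I|\varsigma(I)|+\ell^{-1/2}(1+\|W\|^2).
\]
The sum equals $\max_L(\bm w^TL\bm w-N^{-1}\Tr L)$, where $L$ runs over the matrices $\sum_I\pm\bm 1_I(W_j)$. These have norm one, and the logarithm of their number is at most $CN\ell^{-1/2}(1+\|W\|)$. The Hanson-Wright inequality~\cite{RV} gives
\[
\log\E\bigl[\exp\bigl(\theta(N\bm w^TL\bm w-\Tr L)\bigr)\bigm|W_j\bigr]\le C\theta^2N,\qquad 0\le\theta\le c.
\]
Using~\eqref{eq:ent} conditionally on $W_j$, with $\theta$ a small multiple of $\ell^{-1/4}$, we obtain $\E_\nu\|\Im Z\|_{L^1}\lesssim\ell^{-1/4}$. By (S2),
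\[
\E_\nu\int_{-4}^4\min(1,|Z|)\,\dif E\lesssim\ell^{-1/8}.
\]

Let $\widetilde G$ be the resolvent of $W_{j-1}$. By Schur's formula and (S3),
\[
-1/\widetilde G_{aa}=\omega+Z-W_{aa}+O(\ell^{-1/2}).
\]
Given $a_1,\dots,a_{j-1}$, the index $a$ is uniform among the remaining ones, so (S3) also gives $\E_\nu|\widetilde G_{aa}-G_{aa}|\lesssim\ell^{-1/2}$. Since $\E_\nu|W_{aa}|\lesssim N^{-1/2}$, this proves~\eqref{eq:schur}.

\emph{Step 2: Lower bound on $\omega$.} Let $\ell$ exceed a large constant. Put $\ell_k:=2^k\ell$, and use the subscript $k$ for quantities at $E+\ii\ell_k/N$. Call $E$ \emph{regular} if $\av_a\mathrm{ch}(G_{aa},-1/\omega)_k\le\ell_k^{-1/16}$ whenever $\ell_k\le2N$. By~\eqref{eq:schur}, the other energies in $[-4,4]$ have expected measure $O(\ell^{-1/16})$.

Let $E$ be regular, and let $k$ be the first index with $\Im\omega_k\ge\ell_k^{-1/32}$. Then $\ell_k\le2N$. Suppose that $|\omega_k|\le1/10$. For at least half of the indices $a$ we have $|1/G_{aa}+\omega|_k\le C\ell_k^{-1/16}\le\Im\omega_k/2$, and hence $\Im(G_{aa})_k\ge20\Im\omega_k$. This contradicts $\Im m_k\le\Im\omega_k$. So $|\omega_k|>1/10$. By (S1), $|\omega_{i+1}-\omega_i|\le\Im\omega_i<\ell_i^{-1/32}$ for $i<k$. Hence $|\omega_0|\ge1/20$ for regular $E$. Together with~\eqref{eq:schur}, this gives
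\begin{equation}\label{eq:frac}
\E_\nu\av_a\bigl|\{E\in[-4,4]:|G_{aa}(E+\ii\ell/N)|>40\}\bigr|\lesssim\ell^{-1/16}.
\end{equation}
For bounded $\ell$ this bound is trivial.

\emph{Step 3: Large values.} Fix $a$, and write $f:=G_{aa}$ and $\eta_k:=\ell_k/N$. For $E\in[-3,3]$ with $|f(E+\ii\eta_0)|>120$, let $k$ be the largest index with $|f(E+\ii\eta_k)|>120$. Then $\eta_k<1$. Let $I$ be the interval of the grid $\eta_k\mathbf Z$ that contains $E$. By (S1) we have $40<|f|\le C$ on $I+\ii\eta_k$, and $|f|\le C2^k$ on $I+\ii\eta_0$.

For $p':=39/40$, the function $\Re(-\ii f)^{p'}$ is positive, harmonic and comparable to $|f|^{p'}$. Poisson's formula at height $\eta_k$ above $I$ therefore gives $\int_I|f(E+\ii\eta_0)|^{p'}\dif E\lesssim|I|$. Since $p-p'=1/20$, it follows that $\int_I|f(E+\ii\eta_0)|^p\,\dif E\lesssim2^{k/20}|I|$. Summing over these intervals and using~\eqref{eq:frac} at each scale,
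\begin{equation}\label{eq:large}
\E_\nu\int_{-3}^3\av_a|G_{aa}|^p\,\bm 1(|G_{aa}|>120)\,\dif E\lesssim\sum_{k\ge0}2^{k/20}\ell_k^{-1/16}\lesssim\ell^{-1/16}.
\end{equation}
This proves the first bound in~\eqref{eq:ll}, and also the second one for bounded $\ell$.

\emph{Step 4: Stability.} We have $(m-m_{\rm sc})(m-1/m_{\rm sc})=\omega(m+1/\omega)$. In the bulk $\Im(1/m_{\rm sc})\le-c$, so $|m-1/m_{\rm sc}|\gtrsim1+|m|\gtrsim|\omega|$. Hence
\[
|m-m_{\rm sc}|\lesssim|m+1/\omega|\le\av_a|G_{aa}+1/\omega|.
\]
For regular $E$ we have $|G_{aa}+1/\omega|\lesssim\mathrm{ch}(G_{aa},-1/\omega)+|G_{aa}|\bm 1(|G_{aa}|>120)$. For the other energies we use $|m-m_{\rm sc}|\le121+\av_a|G_{aa}|\bm 1(|G_{aa}|>120)$. The second bound in~\eqref{eq:ll} now follows from~\eqref{eq:schur}, \eqref{eq:large} and Step~2.
\end{proof}

\end{document}
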